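\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Koopman representations of mapping class groups\\ on Markov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a one-holed torus or a four-holed sphere and let $X$ be a relative $SU(2)$-character variety of $\Sigma$. We decompose the unitary representation of the mapping class group on $L^2(X)$ into irreducibles, for every choice of boundary data. This solves a problem of Goldman for these two surfaces. Except on the Cayley cubic, there are two, three or five summands, and they are pairwise inequivalent. The proof rests on an ergodic theorem that detects the tangencies between the invariant circles of two Dehn twists. As corollaries, we classify the self-joinings of the action and show that, for the torus, the representation determines the boundary trace.
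\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a one-holed torus or a four-holed sphere, and let $\Mod(\Sigma)$ be its mapping class group, with each boundary component preserved. Prescribe a conjugacy class of $SU(2)$ for every boundary component. The \emph{relative character variety} $X$ is the space of conjugacy classes of homomorphisms $\pi_1(\Sigma)\to SU(2)$ with these boundary classes. It carries a finite $\Mod(\Sigma)$-invariant measure $\nu$, the symplectic area, which we always assume to be nonzero. Trace functions embed $X$ in a real cubic surface
\begin{equation}\label{eq:cubic}
x^2+y^2+z^2+xyz=Ax+By+Cz+D,
\end{equation}
and we call $X$ a \emph{Markov surface}. When $(A,B,C,D)=(0,0,0,4)$ we call it the \emph{Cayley surface}.

Goldman \cite{Go97} proved that mapping class groups act ergodically on $SU(2)$-character varieties, for surfaces with or without boundary. In \cite[Section 2]{Go06} he posed the problem of decomposing the associated unitary representation, the \emph{Koopman representation}, into irreducibles. We solve this problem for the two surfaces above, which are exactly those with two-dimensional relative character varieties. Surfaces of higher complexity and other compact groups are not treated here.

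\medskip
\noindent\textbf{Main results.}~~~The coordinates $x,y,z$ correspond to three simple closed curves. Let $\tau_x,\tau_y,\tau_z$ be the transformations of $X$ induced by the Dehn twists about these curves if $\Sigma$ is the sphere, and by the squares of these twists if $\Sigma$ is the torus. For $k\ge1$ put
\[
\Lambda_k=\langle\tau_x^k,\tau_y^k,\tau_z^k\rangle .
\]
The image of any finite index subgroup of $\Mod(\Sigma)$ contains some $\Lambda_k$.

There is one visible source of invariant subspaces. Let $V$ be the group of sign changes of the coordinates that preserve \eqref{eq:cubic}. It has order four if $A=B=C=0$, order two if exactly two of $A,B,C$ vanish, and is trivial otherwise. It acts on $X$ and commutes with $\Lambda_1$. For a character $\chi$ of $V$, let $H_\chi$ be the space of functions in $L^2(X,\nu)$ that have mean zero and transform under $V$ according to $\chi$.

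\begin{theorem}[See Corollary \ref{cor:irreducible}]\label{intro:main}
Let $X$ be a Markov surface other than the Cayley surface, and let $k\ge1$. The summands of
\[
L^2(X,\nu)=\C\one\oplus\bigoplus_{\chi\in\widehat V}H_\chi
\]
are irreducible and pairwise inequivalent representations of $\Lambda_k$. In particular, if at most one of $A,B,C$ vanishes, the representation on functions of mean zero is irreducible.
\end{theorem}

For the four-holed sphere, $\Lambda_1$ is the image of $\Mod(\Sigma)$, so this is the required decomposition. For the torus we have $A=B=C=0$ and $D=\kappa+2$, where $\kappa$ is the boundary trace, and we write $X=X_\kappa$.

\begin{theorem}[See Corollary \ref{cor:torus}]\label{intro:torus}
Let $\Sigma$ be the one-holed torus and $-2<\kappa<2$. Then $L^2(X_\kappa)$ is the sum of the constants and two infinite-dimensional irreducible representations of $\Mod(\Sigma)$. No two of the infinite-dimensional representations obtained in this way, for equal or different $\kappa$, are equivalent.
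\end{theorem}

The Cayley surface is a true exception. The action on it is linear, and its decomposition, which has infinite multiplicities, is elementary (Section \ref{sec:example}). All boundary data are therefore covered. We also obtain a classification of joinings (Corollary \ref{cor:joinings}).

These results are consequences of an ergodic theorem for one twist, observed through the invariant functions of another. In action-angle coordinates $(\theta,\phi)$ for $\tau_x$, write a function as $u=\sum_m u_m(\theta)e^{im\phi}$. Let $E_y$ be the conditional expectation onto functions of $y$. If $u_0=0$, then $E_y(u\circ\tau_x^{n})$ tends weakly to zero. For smooth $u$ with suitable support its norm is $O(n^{-1/2})$, so the sum of squared norms over a dyadic block can have a finite nonzero limit.

\begin{theorem}[See Theorem \ref{thm:ergodic} for the precise statement]\label{intro:ergodic}
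Suppose that $(A,C)\neq(0,0)$. There is an explicit nonconstant function $w>0$ such that, for a normalized smooth cutoff $\beta$ and every $u\in L^2(X)$ with $u_0=0$,
\[
\liminf_{N\to\infty}\sum_{n\ge1}\beta(n/N)\,\|E_y(u\circ\tau_x^{n})\|^2\ \ge\ \frac1{2\pi}\sum_{m\ne0}\frac1{|m|}\int w\,|u_m|^2\,d\theta .
\]
On a core for the right side, the limit exists and equality holds.
\end{theorem}

\noindent\textbf{Historical remarks.}~~~Goldman's ergodicity theorem was given another proof in \cite{GX} and was extended to other compact groups by Pickrell and Xia \cite{PiX}. Markov surfaces are the basic cases of the theory. Their topology is described in \cite{BG}. Orbit closures were studied by Previte and Xia \cite{PrX}, and stationary measures by Cantat, Dupont and Martin-Baillon \cite{CDM}. The action on \eqref{eq:cubic} is also the nonlinear monodromy of the sixth Painlev\'e equation. Cantat and Loray \cite{CL} used it to prove irreducibility of that equation in the sense of Malgrange, with the same Cayley exception. None of these results describes the invariant subspaces of $L^2(X)$. To our knowledge, the only Markov surface for which the decomposition was available is the Cayley surface, where it reduces to the abelian example of \cite{Go06}.

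Two ideas used below come from elsewhere. The first is to prove irreducibility by computing limits of renormalized averages of the representation. It was used by Cowling and Steger \cite{CS} for restrictions to lattices, and by Bader and Muchnik \cite{BM} and Boyer, Link and Pittet \cite{BLP} for boundary representations. The second is that the tangency curve of two invariant fibrations distinguishes nonlinear actions from linear ones. It appears in the work of Cantat and Dujardin \cite{CD} on automorphisms of projective surfaces.

\medskip
\noindent\textbf{Strategy of the proof.}~~~There are three steps. The first is Theorem \ref{intro:ergodic}. For smooth functions it is a stationary phase computation at the points where a level curve of $y$ is tangent to a level curve of $x$. The passage to arbitrary functions requires a uniform $L^2$ bound for sums of oscillating functions (Lemma \ref{lem:bounded}).

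The left side of Theorem \ref{intro:ergodic} is defined by the representation alone. Hence an intertwining operator commutes with multiplication by $w(\theta)/|m|$. It also commutes with the twist, which is multiplication by $e^{2im\theta}$. In the second step a degree count separates $w$ from $|m|$. Using two twists, we then show that an intertwining operator is, up to a rank one operator, supported on a finite correspondence of $X$.

The third step shows, by Poincar\'e recurrence, that an invariant correspondence of this kind consists of sign changes.

\section{Koopman representations}

\subsection{Markov surfaces.}

Put $F=x^2+y^2+z^2+xyz-Ax-By-Cz-D$. For the four-holed sphere with boundary traces $a,b,c,d$, the coordinates $x,y,z$ are the traces of the three standard separating curves, and
\[
A=ab+cd,\quad B=bc+ad,\quad C=ac+bd,\quad D=4-a^2-b^2-c^2-d^2-abcd .
\]
For the torus, $x,y,z$ are the negatives of the traces of two generators and of their product. The polynomial $F$ is quadratic in each variable, so it is preserved by the involution
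\[
s_z(x,y,z)=(x,y,C-xy-z)
\]
and by the analogous involutions $s_x,s_y$. Set $\tau_x=s_zs_y$, $\tau_y=s_xs_z$ and $\tau_z=s_ys_x$. We use the following standard description; see \cite{Go97,BG}.

\begin{itemize}
\item[(M1)] $X$ is a compact subset of $\{F=0\}\cap[-2,2]^3$. The set $x(X)$ is the closure of a nonempty open interval $J_x$. For $x_0\in J_x$, the real conic $\{F=0,\ x=x_0\}$ is an ellipse, not reduced to a point, and it is contained in $X$. We call it an \emph{$x$-ellipse}. The same holds for $y$ and $z$.
\item[(M2)] The measure $\nu$ is proportional to $|dx\,dy/\partial_zF|$. Each of the three families of ellipses fills a set of full measure.
\item[(M3)] For the sphere, the three Dehn twists act by $\tau_x^{\pm1},\tau_y^{\pm1},\tau_z^{\pm1}$ and generate the action of $\Mod(\Sigma)$. For the torus, the squares of the three twists act by these maps; moreover $\Mod(\Sigma)$ normalizes $V$ and permutes its three involutions transitively.
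\end{itemize}

\noindent\textbf{Action-angle coordinates.}~~~Write
\[
x=2\cos\theta,\qquad y=2\cos\eta,\qquad z=2\cos\zeta,
\]
and let $I_x,I_y,I_z\subset(0,\pi)$ be the intervals corresponding to $J_x,J_y,J_z$. On a plane $x=2\cos\theta$ the quadratic part of $F$ is $y^2+2\cos\theta\,yz+z^2$. Hence the $x$-ellipse has a parametrization
\begin{equation}\label{eq:ellipse}
y=c_1(\theta)+r(\theta)\cos\phi,\qquad z=c_2(\theta)-r(\theta)\cos(\phi+\theta),\qquad \phi\in\R/2\pi\Z,
\end{equation}
where $c_1,c_2$ and $r>0$ are analytic on $I_x$. On this ellipse $s_z$ is $\phi\mapsto-\phi$ and $s_y$ is $\phi\mapsto-\phi-2\theta$. Thus
\begin{equation}\label{eq:twist}
\tau_x(\theta,\phi)=(\theta,\phi+2\theta).
\end{equation}
Since $|\partial_zF|=2r\sin\theta\,|\sin\phi|$, we may normalize $\nu=d\theta\,d\phi/2\pi$. The analogous formulas hold for $y$ and $z$, with the same normalization.

\medskip
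\noindent\textbf{Sign changes.}~~~The map $\iota_y(x,y,z)=(-x,y,-z)$ preserves $F$ exactly when $A=C=0$. In that case it preserves every $y$-ellipse, and in the coordinates above it is $(\theta,\phi)\mapsto(\pi-\theta,-\phi)$. Define $\iota_x,\iota_z$ in the same way. The group $V$ consists of the identity and those of $\iota_x,\iota_y,\iota_z$ that preserve $F$. It preserves $\nu$, acts essentially freely, and commutes with $s_x,s_y,s_z$.

\subsection{The commutant of the representation.}

Let $\pi(g)u=u\circ g^{-1}$ be the Koopman representation on $L^2(X,\nu)$. Fix $k\ge1$, and let $\cM$ be the von Neumann algebra generated by $\pi(\Lambda_k)$. Let $E_x,E_y,E_z$ be the orthogonal projections onto functions of $x$, of $y$ and of $z$, and let $P_\one$ be the projection onto constants.

By \eqref{eq:twist}, $\tau_x^k$ is an irrational rotation on almost every $x$-ellipse. So $E_x$ is the projection onto the fixed space of $\pi(\tau_x^k)$, and therefore $E_x,E_y,E_z\in\cM$. The following is Goldman's argument for ergodicity.

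\begin{lemma}\label{lem:ergodic}
A measurable function on $X$ that agrees almost everywhere with a function of $x$, and also with a function of $z$, is almost everywhere constant. Hence $\Lambda_k$ acts ergodically and $P_\one\in\cM$.
\end{lemma}

\begin{proof}
Every $x$-ellipse contains a point near which $(x,z)$ are local coordinates. Near such a point the function is almost everywhere constant. As a function of $x$ it is therefore locally constant on the interval $J_x$, up to a null set.
\end{proof}

Our main result can now be stated in its precise form.

\begin{theorem}\label{thm:commutant}
Suppose that $X$ is not the Cayley surface. Then the commutant $\cM'$ is the linear span of $\pi(V)$ and $P_\one$.
\end{theorem}

This span is a commutative algebra. Its minimal projections are $P_\one$ and the projections onto the spaces $H_\chi$, so we obtain the following.

\begin{corollary}\label{cor:irreducible}
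If $X$ is not the Cayley surface, then $\C\one$ and the spaces $H_\chi$, $\chi\in\widehat V$, are irreducible and pairwise inequivalent representations of $\Lambda_k$.
\end{corollary}

\noindent\textbf{Notations.}
\begin{itemize}
\item $\ell=2k$, and $U$ is the unitary operator $u\mapsto u\circ\tau_x^k$. It multiplies $f(\theta)e^{im\phi}$ by $e^{i\ell m\theta}$.
\item $\cK=\ker E_x$ is the space of functions $u=\sum_{m\ne0}u_m(\theta)e^{im\phi}$.
\item $p_y=\frac12(1+\pi(\iota_y))$ if $\iota_y\in V$, and $p_y=1$ otherwise. Similarly for $p_x$ and $p_z$.
\item $T_m$ is the Chebyshev polynomial with $T_m(\cos t)=\cos mt$.
\item $\langle t\rangle$ is the distance from a real number $t$ to $2\pi\Z$.
\item $a\lesssim b$ means that $a\le \mathrm{const}\cdot b$. The constant may depend on $X$, on $k$ and on fixed smooth functions, but not on the variables of summation or integration, nor on $N$.
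\end{itemize}
Statements made for the ordered pair of coordinates $(x,y)$ hold for every ordered pair, and we use them in this way.

\section{Tangencies and a degree lemma}

\subsection{The tangency curve.}

The discriminant of $F$ with respect to $z$ is
\[
\Delta(x,y)=(xy-C)^2-4(x^2+y^2-Ax-By-D).
\]
For $x\in J_x$, let $y_-(x)<y_+(x)$ be the extreme values of $y$ on the $x$-ellipse. For $y\in J_y$, define $x_-(y)<x_+(y)$ in the same way. These are the roots of $\Delta$, so on the respective domains
\begin{equation}\label{eq:disc}
\Delta=(4-x^2)(y_+-y)(y-y_-),\qquad \Delta=(4-y^2)(x_+-x)(x-x_-).
\end{equation}
The functions $y_\pm$ and $x_\pm$ are analytic, algebraic and bounded. In particular they extend continuously to the closed intervals. Write $y_\pm=2\cos\eta_\pm(\theta)$ and $x_\pm=2\cos\theta_\pm(\eta)$. By (M1), $\eta_\pm$ takes values in $\overline{I_y}$ and $\theta_\pm$ takes values in $\overline{I_x}$.

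\begin{lemma}\label{lem:branches}
\begin{itemize}
\item[(a)] The function $y_+$ is either identically $2$, or nonconstant with values in $(-2,2)$. The function $y_-$ is either identically $-2$, or nonconstant with values in $(-2,2)$. Both are constant only on the Cayley surface.
\item[(b)] If $\theta_+-\theta_-$ or $\theta_++\theta_-$ is constant, then $A=C=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If a branch is identically $y_0$, then $\Delta(\cdot,y_0)=0$. Its leading coefficient is $y_0^2-4$, so $y_0=\pm2$. The function $\Delta(\cdot,2)$ is affine, and it is nonpositive on $J_x$ by \eqref{eq:disc}. If $y_+=2$ at one point of $J_x$, this affine function vanishes at an interior point, hence identically, and $y_+\equiv2$. The same argument applies to $y_-$. Finally, if $y_\pm\equiv\pm2$, then $\Delta=(4-x^2)(4-y^2)$, which gives $(A,B,C,D)=(0,0,0,4)$.

(b) Let $\lambda$ be twice the cosine of the constant. Then $x_+^2+x_-^2-\lambda x_+x_-=4-\lambda^2$, that is,
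\[
(x_++x_-)^2=(2+\lambda)x_+x_-+4-\lambda^2 .
\]
From the coefficients of $\Delta$,
\[
x_++x_-=\frac{4A-2Cy}{4-y^2},\qquad x_+x_-=\frac{4y^2-4By-4D-C^2}{4-y^2}.
\]
So the rational function $(x_++x_-)^2$ has at most simple poles. Hence $x_++x_-$ has no pole, which forces $A=C=0$.
\end{proof}

By part (a), the functions $\eta_\pm$ and $\theta_\pm$ are analytic on $I_x$ and $I_y$. The next lemma says that the two tangencies on a $y$-ellipse do not resonate, unless a symmetry exchanges them.

\begin{lemma}\label{lem:resonance}
Suppose that $(A,C)\ne(0,0)$ and that $\theta_+,\theta_-$ are nonconstant. For nonzero integers $m,m'$, the functions $e^{im\theta_+}$ and $e^{im'\theta_-}$ are not identical.
\end{lemma}

\begin{proof}
If they are, then $T_m(x_+/2)=T_{m'}(x_-/2)$. We claim that $x_+$ and $x_-$ are meromorphic functions of the same degree on a compact Riemann surface. If $\Delta$ is irreducible over $\C(y)$, they are exchanged by the involution of the associated double cover. Otherwise they are nonconstant rational functions of $y$. By Gauss's lemma their degrees then add up to at most $\deg_y\Delta=2$, so both have degree one. This proves the claim.

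Comparing degrees gives $|m|=|m'|$. Then $\theta_+-\theta_-$ or $\theta_++\theta_-$ is constant, contrary to Lemma \ref{lem:branches}(b).
\end{proof}

We define the \emph{tangency weight} of the pair $(x,y)$ by
\begin{equation}\label{eq:weight}
w=\frac{\sqrt{4-y_+^2}+\sqrt{4-y_-^2}}{y_+-y_-}=\cot\frac{\eta_--\eta_+}{2}.
\end{equation}
We regard it as a function of $x$, of $\theta$, or on $X$. If $\iota_y\in V$, then $w$ is $\iota_y$-invariant.

\begin{lemma}\label{lem:weight}
Suppose that $X$ is not the Cayley surface.
\begin{itemize}
\item[(a)] The weight $w$ is a positive, analytic, algebraic and nonconstant function of $x\in J_x$.
\item[(b)] The derivative $\theta_\pm'(\eta)$ is nonzero whenever $\theta_\pm(\eta)\in I_x$. For every Borel function $f\ge0$ on $I_x$, extended by zero,
\[
\sum_\pm\int_{I_y}f(\theta_\pm)\,\frac{2\sin\theta_\pm}{x_+-x_-}\,d\eta=\int_{I_x}f\,w\,d\theta .
\]
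\end{itemize}
\end{lemma}

\begin{proof}
(a) The first three properties follow from Lemma \ref{lem:branches}(a). If $w$ is constant, so is $\eta_--\eta_+$. Lemma \ref{lem:branches}(b), for the pair $(y,x)$, then gives $B=C=0$. Hence $y_-=-y_+$ and $\eta_++\eta_-=\pi$. So both $\eta_\pm$ are constant, which is excluded.

(b) Consider the curve $\{\Delta=0\}$ in $I_x\times I_y$. On it, by \eqref{eq:disc},
\[
|\partial_x\Delta|=(4-y^2)(x_+-x_-)\ne0,\qquad |\partial_y\Delta|=(4-x^2)(y_+-y_-)\ne0 .
\]
This proves the first assertion. It also turns the relation $|\partial_x\Delta\,dx|=|\partial_y\Delta\,dy|$ into
\[
\frac{2\sin\theta}{x_+-x_-}\,|d\eta|=\frac{2\sin\eta}{y_+-y_-}\,|d\theta| .
\]
Integrate $f(\theta)$ against this density. Parametrizing the curve by $\eta$ gives the left side of the formula. Up to finitely many points, the curve is also the union of the graphs of the nonconstant $\eta_\pm$. A constant branch contributes zero to \eqref{eq:weight}, so parametrizing by $\theta$ gives the right side.
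\end{proof}

\subsection{A degree lemma.}

\begin{lemma}\label{lem:degree}
Let $f$ be a nonconstant analytic algebraic function on an open interval $J$. Let $g_1,g_2$ be nonconstant real trigonometric polynomials, and let $\lambda\ne0$. Suppose that $g_1(t),g_2(t)\in J$ and $f(g_1(t))=\lambda f(g_2(t))$ for all $t$ in a set of positive measure. Then $g_1$ and $g_2$ have the same degree.
\end{lemma}

\begin{proof}
By analyticity the identity holds on an interval. Let $Y$ be the compact Riemann surface of the irreducible curve containing the graph of $f$. Let $Y'$ be the compact Riemann surface whose function field is generated by $e^{it}$ and $h=f(g_1(t))$.

The pairs $(g_1,h)$ and $(g_2,h/\lambda)$ define two nonconstant holomorphic maps $Y'\to Y$. These maps have the same degree, because $h$ and $h/\lambda$ do. Hence $g_1$ and $g_2$ have the same degree as meromorphic functions on $Y'$. A real trigonometric polynomial of degree $d$ is a rational function of degree $2d$ in $e^{it}$, and the lemma follows.
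\end{proof}

\subsection{Two basic examples.}\label{sec:example}

\noindent\textbf{The one-holed torus.}~~~For $X_\kappa$ with $-2<\kappa<2$ we have $y_\pm^2=4(\kappa+2-x^2)/(4-x^2)$. Therefore
\begin{equation}\label{eq:torusweight}
w(\theta)^{-2}=\frac{\kappa-2\cos2\theta}{2-\kappa}.
\end{equation}

\noindent\textbf{The Cayley surface.}~~~Here $w=0$. The map $(s,t)\mapsto-2(\cos s,\cos t,\cos(s+t))$ identifies $X$ with $(\R/2\pi\Z)^2/\pm1$, and $\nu$ with a multiple of Haar measure. The mapping class group acts linearly through a group $\Gamma$. This is $PSL_2(\Z)$ for the torus, and its level two congruence subgroup for the sphere.

By Fourier series, $L^2(X)=\ell^2(\Z^2/\pm1)$. The stabilizer $P$ of a nonzero vector is a maximal parabolic subgroup of $\Gamma$. It is its own commensurator, so $\ell^2(\Gamma/P)$ is irreducible by Mackey's criterion \cite{Ma}. All nonzero multiples of a vector have the same stabilizer. Thus the functions of mean zero decompose into infinitely many copies of $\ell^2(\Gamma/P)$ for each cusp of $\Gamma$. There is one cusp for the torus and there are three for the sphere.

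\medskip
From now on $X$ is not the Cayley surface.

\section{An ergodic theorem for twists}

Fix a smooth function $\beta\ge0$ supported in $[1,2]$, with $\int\beta(t)\,dt/t=1$. For $v\in\cK$ put
\[
q_N(v)=\sum_{n\ge1}\beta(n/N)\,\|E_yU^nv\|^2 .
\]
Let $Q_0$ be the positive self-adjoint operator on $\cK$ that multiplies the $m$-th Fourier coefficient by $w(\theta)/(\pi\ell|m|)$. It commutes with $p_y$. Set
\[
Q=Q_0\quad\text{if }\iota_y\notin V,\qquad\qquad Q=2Q_0\,p_y\quad\text{if }\iota_y\in V .
\]
Let $q(v)=\|Q^{1/2}v\|^2$, with $q(v)=\infty$ outside the domain of $Q^{1/2}$.

We need to avoid finitely many ellipses. Let $Z_y\subset\overline{I_y}$ be the set of values of $\eta_\pm$ at the endpoints of $I_x$, and put
\[
Z_x=\{\theta_\pm(\eta):\ \eta\in Z_y\cup\partial I_y\}.
\]
A \emph{test vector} is a finite sum $u=\sum_{m\neq0}u_m(\theta)e^{im\phi}$ with $u_m\in C_c^\infty(I_x\setminus Z_x)$. If $\iota_y\in V$, then $\theta_++\theta_-=\pi$, so $p_y$ preserves test vectors. Since $w$ is continuous on $I_x$, test vectors form a core for $Q$, and hence for $Q^{1/2}$.

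\begin{theorem}\label{thm:ergodic}
\begin{itemize}
\item[(a)] For every test vector $u$, one has $\lim_{N}q_N(u)=q(u)$.
\item[(b)] For every $v\in\cK$, one has $\liminf_Nq_N(v)\ge q(v)$.
\end{itemize}
\end{theorem}

The proof uses three lemmas and is completed at the end of this section.

\subsection{Reduction to tangencies.}

\begin{lemma}\label{lem:phase}
Let $u$ be a test vector. Then $\|E_yU^nu-W_n^+u-W_n^-u\|\lesssim1/n$, where
\[
W_n^\pm u=n^{-1/2}\sum_m a_{m,\pm}(\eta)\,e^{i\ell mn\theta_\pm(\eta)}.
\]
The functions $a_{m,\pm}$ depend linearly on $u_m$. They are smooth and compactly supported in the open set $\{\eta\in I_y\setminus Z_y:\theta_\pm(\eta)\in I_x\}$, and
\begin{equation}\label{eq:amplitude}
|a_{m,\pm}|^2=\frac{1}{\pi\ell|m|}\,\frac{2\sin\theta_\pm}{x_+-x_-}\,|u_m(\theta_\pm)|^2 .
\end{equation}
If $\iota_y\in V$, then $W_n^-u=W_n^+\pi(\iota_y)u$.
\end{lemma}

\begin{proof}
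We may assume that $u=f(\theta)e^{im\phi}$. The projection $E_y$ averages over each $y$-ellipse with respect to its angle. Under this average $x$ has the arcsine law on $[x_-,x_+]$. The two points of the ellipse with a given $x$ are exchanged by $s_z$, which reverses $\phi$. Therefore
\begin{equation}\label{eq:abel}
E_yU^nu\,(\eta)=\frac1\pi\int_{\theta_+}^{\theta_-}f(\theta)\,T_m\!\left(\frac{y-c_1(\theta)}{r(\theta)}\right)\frac{2\sin\theta\;e^{i\ell mn\theta}}{\sqrt{(x_+-2\cos\theta)(2\cos\theta-x_-)}}\,d\theta .
\end{equation}

For $\eta$ near $\partial I_y$, the endpoints $\theta_\pm$ stay away from the support of $f$, by the choice of $Z_x$. One integration by parts then bounds \eqref{eq:abel} by $O(1/n)$, uniformly.

For $\eta$ in a compact subset of $I_y$, the difference $\theta_--\theta_+$ is bounded below. The amplitude in \eqref{eq:abel} is $\big((\theta-\theta_+)(\theta_--\theta)\big)^{-1/2}$ times a function with uniformly bounded derivatives in $\theta$. Separate the endpoints by a partition of unity, and use the classical formula \cite[Section 2.8]{Er}
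\[
\int_0^\infty h(s)\,s^{-1/2}e^{i\lambda s}\,ds=h(0)\sqrt{\pi/|\lambda|}\;e^{i\sgn(\lambda)\pi/4}+O(|\lambda|^{-1}).
\]
The error is uniform when $h$ has bounded support and bounded $C^2$ norm. We obtain the stated expansion, with
\[
a_{m,\pm}=e^{\pm i\sgn(m)\pi/4}\;T_m\!\left(\frac{y-c_1(\theta_\pm)}{r(\theta_\pm)}\right)f(\theta_\pm)\left(\frac{2\sin\theta_\pm}{\pi\ell|m|(x_+-x_-)}\right)^{1/2}.
\]
At an endpoint we have $\Delta=0$, so the argument of $T_m$ is $1$ or $-1$. This gives \eqref{eq:amplitude}. The assertion on supports follows from the definition of $Z_x$. The last assertion follows from the substitution $\theta\mapsto\pi-\theta$, which exchanges the endpoints.
\end{proof}

Write $W_n=W_n^++W_n^-$.

\begin{lemma}\label{lem:limit}
For test vectors $u,v$, one has $\sum_n\beta(n/N)\langle W_nv,W_nu\rangle\to\langle v,Qu\rangle$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By polarization we may take $v=u$. The sums $\sum_n\beta(n/N)n^{-1}e^{int}$ are uniformly bounded. They tend to $1$ if $e^{it}=1$, and to $0$ otherwise. Expand $\|W_nu\|^2$. The phases are analytic in $\eta$, so by dominated convergence the product of the terms indexed by $(m,\epsilon)$ and $(m',\epsilon')$ contributes to the limit only if $e^{i\ell m\theta_\epsilon}\equiv e^{i\ell m'\theta_{\epsilon'}}$.

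A constant branch $\theta_\epsilon$ equals $0$ or $\pi$, and its amplitudes vanish. For a nonconstant branch and $\epsilon=\epsilon'$, the condition forces $m=m'$. Hence
\[
\sum_n\beta(n/N)\|W_n^\pm u\|^2\longrightarrow q^\pm(u):=\sum_m\int|a_{m,\pm}|^2\,d\eta .
\]
By \eqref{eq:amplitude} and Lemma \ref{lem:weight}(b), $q^+(u)+q^-(u)=\langle u,Q_0u\rangle$.

If $\iota_y\notin V$, Lemma \ref{lem:resonance} shows that the terms with $\epsilon\ne\epsilon'$ do not contribute, and we are done. If $\iota_y\in V$, then $W_nu=2W_n^+p_yu$ and $q^+(p_yu)=q^-(p_yu)$. The limit is then $4q^+(p_yu)=2\langle p_yu,Q_0p_yu\rangle$, as required.
\end{proof}

\subsection{Uniform boundedness.}

For a test vector $u$, put
\[
B_Nu=\sum_n\beta(n/N)\,U^{-n}W_nu .
\]
The triangle inequality bounds its norm only by $O(\sqrt N)$.

\begin{lemma}\label{lem:bounded}
For every test vector $u$, one has $\sup_N\|B_Nu\|<\infty$.
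\end{lemma}

\begin{proof}
By Lemma \ref{lem:phase}, Lemma \ref{lem:weight}(b) and a partition of unity, it is enough to bound
\[
G_N=\sum_n\beta(n/N)\,n^{-1/2}\,U^{-n}\big(a(\eta)e^{int(\eta)}\big).
\]
Here $a$ is smooth and supported in a compact interval $K\subset I_y\setminus Z_y$, and $t$ is a smooth function with $t'\ne0$ on $K$.

Put $b_N(s)=\sum_n\beta(n/N)n^{-1/2}e^{ins}$. By Poisson summation,
\begin{equation}\label{eq:kernel}
|b_N(s)|\lesssim\frac{N^{1/2}}{(1+N\langle s\rangle)^{2}},\qquad |b_N'(s)|\lesssim\frac{N^{3/2}}{(1+N\langle s\rangle)^{2}}.
\end{equation}
The $j$-th Fourier coefficient of $G_N$ in $\phi$ is
\[
g_j(\theta)=\frac1{2\pi}\int_{-\pi}^{\pi}a(\eta)\,b_N\big(t(\eta)-\ell j\theta\big)\,e^{-ij\phi}\,d\phi,\qquad \eta=\eta(\theta,\phi),
\]
and $\|G_N\|^2=\sum_j\int_{I_x}|g_j|^2\,d\theta$. We estimate $g_j$ in two ways.

\medskip
\noindent\textbf{First bound.}~~~By \eqref{eq:ellipse}, $\eta$ is monotone in $\phi$ on $[0,\pi]$ and on $[-\pi,0]$. The total variation of $a(\eta)\,b_N(t(\eta)-\ell j\theta)$ in $\phi$ is therefore at most twice its total variation in $\eta\in K$. By \eqref{eq:kernel} this is $O(\sqrt N)$. Hence
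\begin{equation}\label{eq:first}
|g_j(\theta)|\lesssim\sqrt N/|j|\qquad(j\ne0).
\end{equation}

\noindent\textbf{Second bound.}~~~On each half of the ellipse, $|d\phi|=|dy|/\sqrt{(y_+-y)(y-y_-)}$. The difference $y_+-y_-$ is bounded below on the ellipses that meet $\{\eta\in K\}$. Indeed, it can tend to zero only at an endpoint of $I_x$, and the common limit of $\eta_\pm$ would then lie in $K\cap Z_y=\emptyset$. So on the support of $a$,
\[
|d\phi|\lesssim\big(|y-y_+|^{-1/2}+|y-y_-|^{-1/2}\big)\,|dy| .
\]
Let $t_\pm(\theta)$ be the value of $t$ at the point of $K$ nearest to $\eta_\pm(\theta)$. On $K$ we have $|t-t_\pm|\lesssim|y-y_\pm|$ and $|dy|\lesssim|dt|$. Using \eqref{eq:kernel}, we obtain
\begin{equation}\label{eq:second}
|g_j(\theta)|\lesssim\sum_\pm\int_{t(K)}\frac{|b_N(s-\ell j\theta)|}{|s-t_\pm(\theta)|^{1/2}}\,ds\lesssim\sum_\pm\big(1+N\langle t_\pm(\theta)-\ell j\theta\rangle\big)^{-1/2}.
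\end{equation}

\noindent\textbf{Summation.}~~~The sets $\eta_\pm^{-1}(K)$ are compact in $I_x$, again because $K\cap Z_y=\emptyset$. So the functions $t_\pm$ are Lipschitz on $I_x$. Hence there is $j_0\ge1$ such that, for $|j|\ge j_0$, the maps $\theta\mapsto t_\pm(\theta)-\ell j\theta$ are monotone with slope comparable to $|j|$ in absolute value. Modulo $2\pi$, they send Lebesgue measure on $I_x$ to measures with uniformly bounded densities. Combining \eqref{eq:first} and \eqref{eq:second},
\[
\sum_{|j|\ge j_0}\int_{I_x}|g_j|^2\,d\theta\lesssim\int_0^\pi\sum_{j\ne0}\min\Big(\frac1{Ns},\frac N{j^2}\Big)\,ds\le\int_0^\pi\frac{4\,ds}{\sqrt s}.
\]
The finitely many remaining $g_j$ are uniformly bounded by \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
Part (a) follows from Lemmas \ref{lem:phase} and \ref{lem:limit}, since the error terms contribute $O(N^{-1/2})$.

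For (b), let $u$ be a test vector. As $W_nu$ is a function of $y$,
\begin{equation}\label{eq:dual}
\langle v,B_Nu\rangle=\sum_n\beta(n/N)\,\langle E_yU^nv,W_nu\rangle\qquad(v\in\cK).
\end{equation}
If $v$ is a test vector, this tends to $\langle v,Qu\rangle$, by the same two lemmas. By Lemma \ref{lem:bounded} and density, it does so for every $v\in\cK$. We may assume that $L=\liminf_Nq_N(v)$ is finite. The Cauchy--Schwarz inequality in \eqref{eq:dual} gives
\[
|\langle v,Qu\rangle|^2\le L\,\langle u,Qu\rangle .
\]
Test vectors form a core, so this holds for all $u$ in the domain of $Q$. Taking $u=\one_{[0,R]}(Q)v$ gives $q(u)\le L$. Now let $R\to\infty$.
\end{proof}

\section{Irreducibility of the Koopman representation}

\subsection{Multiplication operators.}

\begin{proposition}\label{prop:multiplier}
For every bounded Borel function $f$, the operator $f(w)\,p_y(1-E_x)$ belongs to $\cM$. Moreover $\pi(V)\subset\cM$.
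\end{proposition}

\begin{proof}
Let $T\in\cM'$ be unitary. It preserves $\cK$ and commutes with $U$ and $E_y$, so $q_N(Tu)=q_N(u)$. By Theorem \ref{thm:ergodic}, $q(Tu)\le q(u)$ for test vectors $u$. Since $q$ is closed and test vectors form a core, this holds on the whole domain of $q$. The same is true of $T^{-1}$. So $T$ preserves $q$, and it commutes with the spectral projections of $Q$. Unitaries span $\cM'$, hence these projections, extended by zero to $\cK^\perp$, belong to $\cM$. In particular the support projection $p_y(1-E_x)$ of $Q$ belongs to $\cM$.

For $j\ge1$, let $\cK_j$ be the subspace of $p_y\cK$ with Fourier modes $m=\pm j$. On it $Q$ is multiplication by $\gamma w/j$, where $\gamma>0$ does not depend on $j$. The joint spectral measure of $(U,Q)$ on $\cK_j$ is absolutely continuous with respect to the sum $\sigma_j$ of the images of Lebesgue measure on $I_x$ under the two curves
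\begin{equation}\label{eq:curves}
\theta\longmapsto\big(e^{\pm i\ell j\theta},\ \gamma w(\theta)/j\big).
\end{equation}
Suppose that $\sigma_j$ and $\sigma_{j'}$ are not mutually singular. Then there are a sign and a constant $c$ such that, for $\theta$ in a set of positive measure,
\begin{equation}\label{eq:coincidence}
\frac{w(\theta)}{j}=\frac{w(\theta')}{j'},\qquad\text{where }\theta'=\pm\frac j{j'}\,\theta+c\in I_x .
\end{equation}
Put $\theta=j't$, and apply Lemma \ref{lem:degree} to $w$, as a function of $x$, with $g_1=2\cos j't$ and $g_2=2\cos(\pm jt+c)$. We get $j=j'$.

Thus the measures $\sigma_j$ are mutually singular. The projection $P_j$ onto $\cK_j$ is therefore a joint spectral projection of $(U,Q)$, and it lies in $\cM$. It follows that
\[
f(w)\,p_y(1-E_x)=\sum_{j\ge1}f(jQ/\gamma)P_j\in\cM .
\]

Finally, suppose that $\iota_y\in V$. The result for the pairs $(x,y)$ and $(z,y)$ shows that $p_y(1-E_x)$ and $p_y(1-E_z)$ lie in $\cM$. By Lemma \ref{lem:ergodic}, the join of these two projections and $P_\one$ is $p_y$. Hence $\pi(\iota_y)\in\cM$, and likewise for the other elements of $V$.
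\end{proof}

\subsection{Localization of intertwining operators.}

Let $w_1$ and $w_3$ be the tangency weights of the pairs $(x,y)$ and $(z,y)$. They are functions of $x$ and of $z$ respectively. The next lemma removes the factor $1-E_x$ from Proposition \ref{prop:multiplier}.

\begin{lemma}\label{lem:local}
Let $T\in\cM'$ satisfy $T=Tp_y$. There is a constant $c$ such that $T-cP_\one$ commutes with multiplication by all bounded Borel functions of $w_1$ and of $w_3$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:multiplier}, $T$ and $T^*$ commute with $p_y$, and then with all operators $f(w_1)(1-E_x)$ and $f(w_3)(1-E_z)$. Suppose that $u$ is supported in $\{w_1\in J\}$ for an interval $J$. Then so is $T(1-E_x)u$, and therefore
\begin{equation}\label{eq:off}
Tu=E_xTE_xu\quad\text{outside }\{w_1\in J\}.
\end{equation}
The same holds with $z,w_3$ in place of $x,w_1$, and with $T^*$ in place of $T$.

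Let $X^\circ$ be the set of points of $X$ with $x\in J_x$ and $z\in J_z$ at which $(x,z)$ are local coordinates. Let $O$ be the set of pairs $(\xi,\xi')\in X^\circ\times X^\circ$ with $w_1(\xi)\ne w_1(\xi')$ and $w_3(\xi)\ne w_3(\xi')$. It is open and has full measure.

Given $(\xi,\xi')\in O$, choose small closed coordinate rectangles $R,R'$ around $\xi,\xi'$, so that $w_1$ has disjoint ranges on $R$ and $R'$, and so does $w_3$. For $u\in L^2(R)$, formula \eqref{eq:off} shows that the restriction of $Tu$ to $R'$ is a function of $x$ and also a function of $z$. It is thus constant. Applying the same argument to $T^*$, we find a number $c(\xi,\xi')$ such that
\begin{equation}\label{eq:constant}
\langle Tu,u'\rangle=c(\xi,\xi')\,\langle P_\one u,u'\rangle\qquad\big(u\in L^2(R),\ u'\in L^2(R')\big).
\end{equation}

Let $\hat R,\hat R'$ be the unions of the $x$-ellipses that meet $R,R'$. For $u\in L^2(\hat R)$ and $u'\in L^2(\hat R')$, both sides of \eqref{eq:constant} depend only on $E_xu$ and $E_xu'$, by \eqref{eq:off}. Also $E_xL^2(R)=E_xL^2(\hat R)$, and similarly for $R'$. So \eqref{eq:constant} holds on $L^2(\hat R)\times L^2(\hat R')$.

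In particular the locally constant function $c(\xi,\xi')$ depends only on the $x$-coordinates of $\xi$ and $\xi'$. By symmetry it depends only on their $z$-coordinates. Lemma \ref{lem:ergodic}, applied in each variable, shows that it is a constant $c$.

Any two $x$-ellipses with different values of $w_1$ contain points that form a pair in $O$. By a covering argument, $T-cP_\one$ therefore has no matrix coefficients between $L^2(\{w_1<s\})$ and $L^2(\{w_1>s\})$, in either direction and for any $s$. The level sets of $w_1$ are null, so $T-cP_\one$ commutes with all bounded functions of $w_1$. The same argument applies to $w_3$, with the same constant.
\end{proof}

\subsection{Invariant correspondences.}

\begin{lemma}\label{lem:correspondence}
Suppose that $T\in\cM'$ commutes with all bounded Borel functions of $w_1$ and of $w_3$. Then $T$ lies in the linear span of $\pi(V)$.
\end{lemma}

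\begin{proof}
The weights are algebraic and nonconstant, so they have finitely many critical points. Up to a null set, $X$ is therefore a finite union of open sets on which $\Phi=(w_1,w_3)$ is a diffeomorphism onto its image. An operator that commutes with the functions of $\Phi$ is decomposable over $\Phi$. Hence
\[
Tu(\xi)=\sum_{\xi':\ \Phi(\xi')=\Phi(\xi)}K(\xi,\xi')\,u(\xi')
\]
for a measurable function $K$.

Give $\cZ=\{(\xi,\xi'):K(\xi,\xi')\neq0\}$ the measure obtained by counting in $\xi'$ and integrating in $\xi$ against $\nu$. This measure is finite, and both of its marginals are absolutely continuous. For almost every $\xi$, the measure $\sum_{\xi'}K(\xi,\xi')\delta_{\xi'}$ is determined by $T$, as one sees by testing on a countable dense set of continuous functions. Since $T\in\cM'$, it follows that $K$, the set $\cZ$ and its measure are invariant under the diagonal action of $\Lambda_k$, up to null sets.

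We show that $\cZ$ is contained in the union of the graphs of the elements of $V$. All statements below concern almost every $(\xi,\xi')\in\cZ$, and primes denote the coordinates of $\xi'$. Put $\tau=\tau_x^k$.

\medskip
\noindent\textbf{Step 1:}~~$\theta'\in\pm\theta+\pi\mathbb Q$ and $\zeta'\in\pm\zeta+\pi\mathbb Q$.

Let $G$ be the closed subgroup of $(\R/2\pi\Z)^2$ generated by $(\ell\theta,\ell\theta')$. Both $\theta$ and $\theta'$ are irrational multiples of $\pi$. So $G$ contains a circle $t\mapsto(at,bt)$, with $a,b$ nonzero coprime integers. Consider any such circle.

We have $w_3(\tau^n\xi)=w_3(\tau^n\xi')$ for all $n$. By continuity and \eqref{eq:ellipse}, $w_3(g_1(t))=w_3(g_2(t))$ for all but finitely many $t$ modulo $2\pi$. Here $g_1$ and $g_2$ are the $z$-coordinates of the points obtained by rotating $\xi$ and $\xi'$ through the angles $at$ and $bt$. They are trigonometric polynomials of degrees $|a|$ and $|b|$. Lemma \ref{lem:degree} gives $|a|=|b|$.

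Hence $G$ is not the whole torus, and its identity component has slope $\pm1$. This proves the first assertion. The second follows by exchanging $x$ and $z$.

\medskip
\noindent\textbf{Step 2:}~~there are signs $\epsilon_1,\epsilon_3$ with $x'=\epsilon_1x$ and $z'=\epsilon_3z$, and the range of $z$ on the $x$-ellipse of $\xi'$ is $\epsilon_3$ times its range on the $x$-ellipse of $\xi$.

By Step 1,
\begin{equation}\label{eq:conic}
z^2+z'^2-\lambda zz'=4-\lambda^2
\end{equation}
for some $\lambda$ in a fixed countable subset of $[-2,2]$. By Poincar\'e recurrence, \eqref{eq:conic} holds with the same $\lambda$ at infinitely many points $(\tau^n\xi,\tau^n\xi')$. The closure of this orbit is a finite union of circles of slope $\pm1$, and on each of them $z$ and $z'$ are trigonometric polynomials of degree one. So \eqref{eq:conic} holds identically on one of these circles.

Suppose that $|\lambda|<2$. Then \eqref{eq:conic} defines an ellipse, which contains a nonconstant affine image of a circle. That image must be the whole ellipse. Hence $z$ takes both values $2$ and $-2$ on the $x$-ellipse of $\xi$. By Lemma \ref{lem:branches}(a) for the pair $(x,z)$, the surface $X$ is the Cayley surface, a contradiction.

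Thus $\lambda=\pm2$. So $z'=\epsilon_3z$, both at $(\xi,\xi')$ and along the whole circle, which gives the assertion on ranges. Exchanging $x$ and $z$ gives $x'=\epsilon_1x$.

\medskip
\noindent\textbf{Step 3:}~~$\xi'\in V\xi$.

Fix signs $\epsilon_1,\epsilon_3$ that occur on a set of positive measure. The discriminant of $F$ with respect to $y$ is
\[
\widetilde\Delta(x,z)=(xz-B)^2-4(x^2+z^2-Ax-Cz-D).
\]
By Step 2 and the factorization \eqref{eq:disc} for the pair $(x,z)$, we have $\widetilde\Delta(\epsilon_1x,\epsilon_3\,\cdot\,)=\widetilde\Delta(x,\cdot\,)$ for infinitely many $x$. Comparing coefficients gives $\epsilon_1A=A$, $\epsilon_1\epsilon_3B=B$ and $\epsilon_3C=C$. So the sign change $v=(\epsilon_1,\epsilon_1\epsilon_3,\epsilon_3)$ belongs to $V$.

The points $\xi'$ and $v\xi$ have the same $x$- and $z$-coordinates, hence $\xi'=v\xi$ or $\xi'=s_yv\xi$. In the second case, recurrence gives $n\ge1$ with $\tau^ns_yv\xi=s_yv\tau^n\xi$. Since $s_y$ conjugates $\tau$ to $\tau^{-1}$, we get $\tau^{2n}\xi=\xi$, which happens only on a null set. This proves Step 3.

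\medskip
We conclude that $Tu(\xi)=\sum_{v\in V}K(\xi,v\xi)\,u(v\xi)$. The coefficients $K(\xi,v\xi)$ are $\Lambda_k$-invariant functions of $\xi$, so they are constant by Lemma \ref{lem:ergodic}.
\end{proof}

\subsection{Main theorem and corollaries.}

\begin{proof}[Proof of Theorem \ref{thm:commutant}]
Clearly $\pi(V)$ and $P_\one$ lie in $\cM'$. Conversely, let $T\in\cM'$. For $\chi\in\widehat V$, let $P_\chi\in\cM'$ be the projection onto the $\chi$-isotypic subspace of $L^2(X)$. Then $T=\sum_\chi TP_\chi$.

For each $\chi$, one of the projections $p_x,p_y,p_z$ dominates $P_\chi$. Indeed, if $|V|\le2$ then one of them is the identity, and if $|V|=4$ then $\chi$ is trivial on one of the three involutions. After renaming the coordinates we may assume that it is $p_y$. Lemmas \ref{lem:local} and \ref{lem:correspondence} then show that $TP_\chi$ lies in the span of $\pi(V)$ and $P_\one$.
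\end{proof}

For the one-holed torus, write $H_\chi^\kappa$ for the summands of $L^2(X_\kappa)$.

\begin{corollary}\label{cor:torus}
For each $k\ge1$, the representations $H_\chi^\kappa$ of $\Lambda_k$, with $-2<\kappa<2$ and $\chi\in\widehat V$, are pairwise inequivalent. Under $\Mod(\Sigma)$, the irreducible summands of $L^2(X_\kappa)$ are
\[
\C\one,\qquad H_1^\kappa,\qquad \bigoplus_{\chi\ne1}H_\chi^\kappa ,
\]
and no two of the infinite-dimensional ones, for equal or different $\kappa$, are equivalent.
\end{corollary}

\begin{proof}
Let $T:H_\chi^\kappa\to H_{\chi'}^{\kappa'}$ be a unitary operator that intertwines $\tau_x^k,\tau_y^k,\tau_z^k$. We mark objects attached to $X_{\kappa'}$ with a prime. Rename the coordinates so that $\chi(\iota_y)=1$.

The group $V$ preserves test vectors, since $\iota_x$ is the map $\phi\mapsto\phi+\pi$. So the test vectors in each summand form a core for the restriction of $q$ to it. As in the proof of Proposition \ref{prop:multiplier}, Theorem \ref{thm:ergodic} applied to $T$ and $T^{-1}$ shows that $T$ intertwines $(U,Q)$ with $(U',Q')$.

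The space $H_\chi^\kappa\cap\cK$ is nonzero and $Q$ is injective on it. Hence some measure $\sigma_j$ is not singular to some $\sigma'_{j'}$. By \eqref{eq:curves} and \eqref{eq:torusweight}, there is a constant $c$ such that
\[
j^2\,\frac{\kappa-2\cos2\theta}{2-\kappa}=j'^2\,\frac{\kappa'-2\cos(2j\theta/j'+c)}{2-\kappa'}
\]
on a set of positive measure, hence for all $\theta$. Comparing frequencies gives $j=j'$, and comparing amplitudes gives $\kappa=\kappa'$. Then $\chi=\chi'$ by Corollary \ref{cor:irreducible}.

By the same corollary, a $\Mod(\Sigma)$-invariant subspace of functions of mean zero is a sum of spaces $H_\chi^\kappa$. By (M3), $\Mod(\Sigma)$ preserves $H_1^\kappa$ and permutes the other three transitively. This gives the decomposition. Inequivalence follows by restriction to $\Lambda_1$.
\end{proof}

Recall that a \emph{joining} of two probability measure preserving actions is an invariant measure on the product space with the given marginals. In the last statement we normalize $\nu$ to have mass one.

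\begin{corollary}\label{cor:joinings}
If $X$ is not the Cayley surface, every self-joining of the action of $\Lambda_k$ on $(X,\nu)$ is a convex combination of $\nu\otimes\nu$ and the graph measures of the elements of $V$. For distinct $\kappa,\kappa'\in(-2,2)$, the only joining of the actions on $X_\kappa$ and $X_{\kappa'}$ is the product measure.
\end{corollary}

\begin{proof}
A joining defines a bounded intertwining operator between the two $L^2$ spaces, and it is determined by this operator. By Theorem \ref{thm:commutant}, a self-joining is a linear combination of the listed measures. These are mutually singular probability measures, so the combination is convex. In the second case the operator vanishes on functions of mean zero, by Corollaries \ref{cor:irreducible} and \ref{cor:torus}.
\end{proof}

\end{document}
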